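# Totaro's conjecture for $F_4$, $E_6$ and the spin groups up to $\mathrm{Spin}(14)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Totaro conjectured that the Chow ring of the classifying space of a complex algebraic group $G$ is $MU^*BG\,\hat\otimes_{MU^*}\mathbb Z$ whenever $MU^*BG$ is concentrated in even degrees. We prove both the evenness and the conjecture for $F_4$, $E_6$, $\mathrm{Spin}_n$ with $n\le14$, $PGL_n$ with $n$ squarefree, and extraspecial $2$-groups of order at most $2^{13}$. We also prove them for $E_7$ at odd primes and for $E_8$ at primes $p\ge5$. The proof uses equivariant push-forwards from the cones over the orbits in a projective space, carried out in cobordism.

## 1. Introduction

We work over $\mathbb C$. Groups are linear algebraic, and the exceptional groups are simply connected. Put $\mathbb L=MU^*(\mathrm{pt})$. For a subring $\Lambda\subset\mathbb Q$, put
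$$MU^*BG\,\hat\otimes\,\Lambda=\varprojlim_n\, MU^*(BG_n)\otimes_{\mathbb L}\Lambda ,$$
where the $BG_n$ are finite skeleta of $BG$. For $\Lambda=\mathbb Z$ this is Totaro's topological tensor product [T1, §2]. For $\Lambda=\mathbb Z_{(p)}$ it is $BP^*BG\,\hat\otimes_{BP^*}\mathbb Z_{(p)}$. Totaro factored the cycle map through a homomorphism
$$\mathrm{CH}^*BG\otimes\Lambda\longrightarrow MU^*BG\,\hat\otimes\,\Lambda. \tag{1}$$

**Totaro's conjecture** [T1]. If the $p$-local complex cobordism of $BG$ is concentrated in even degrees, then (1) is an isomorphism for $\Lambda=\mathbb Z_{(p)}$.

The evenness hypothesis had itself been conjectured by Kono and Yagita [KoY].

### Previous results

The map (1) is always bijective in codimension at most $2$ [T1]. For connected $G$ the conjecture is easy away from the torsion primes. It is also known for:

- finite abelian groups, symmetric groups, $GL_n$, $Sp_{2n}$, $O_n$, $SO_{2n+1}$ and $SO_4$ (Totaro and Pandharipande, see [T1]);
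- $SO_{2n}$ (Field [F], Inoue–Yagita [IY]);
- $G_2$ and $\mathrm{Spin}_7$ (Guillot [G], Yagita [Y1]);
- $PGL_p$ for $p$ prime (Vezzosi [Ve], Vistoli [Vi], Kameko–Yagita [KaY]).

Molina Rojas [M] computed the Chow ring for $\mathrm{Spin}_8$. Yagita [Y3] treated the extraspecial group $2^{1+4}_+$, and [T2] treats other small finite groups. For $\mathrm{Spin}_{10}$, Baek [B] recently determined the Chow ring modulo torsion.

On the topological side, evenness is known for spin groups of small rank and in several exceptional cases, including $(G,p)=(F_4,3)$, $(E_7,3)$ and $(E_8,5)$ [KoY, KaY]. The Chow rings in these exceptional cases remained unknown. For $(F_4,3)$, Yagita reduced the surjectivity of (1) to the algebraicity of one class $x_8^2$, and recorded that question as open [Y2, §7].

### New results

**Theorem A.** *Let $G$ and $m$ be as in one of the following rows.*

| $G$ | $m$ |
|---|---|
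| $F_4$, $E_6$ | $1$ |
| $\mathrm{Spin}_n$ with $n\le 14$ | $1$ |
| $E_7$ | $2$ |
| $E_8$ | $6$ |
| $PGL_n$ | the product of the primes $p$ with $p^2\mid n$ |
| extraspecial of order $2^{2k+1}$ with $k\le 6$ | $1$ |

*Let $\Lambda\subset\mathbb Q$ be a subring containing $1/m$. Then:*

(a) *The map (1) is an isomorphism.*

(b) *The complex cobordism of $BG$ with $\Lambda$-coefficients is concentrated in even degrees, and the algebraic cobordism of $BG$ with $\Lambda$-coefficients maps isomorphically onto it.*

(c) *The $\Lambda$-algebra $\mathrm{CH}^*BG\otimes\Lambda$ is finitely generated.*

(d) *For every prime $p\nmid m$ and every height $h\geq1$, the Morava K-theory $K(h)^*BG$ at $p$ is concentrated in even degrees.*

To my knowledge, (a) is new in the following cases:

- $F_4$ and $E_6$ at $2$ and at $3$, $E_7$ at $3$, and $E_8$ at $5$;
- $\mathrm{Spin}_9,\dots,\mathrm{Spin}_{14}$;
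- $PGL_n$ with $n$ composite, at the primes dividing $n$ exactly once;
- the extraspecial groups of orders $2^7,\dots,2^{13}$.

Even the evenness statements appear to be new for $\mathrm{Spin}_{11},\dots,\mathrm{Spin}_{14}$ and, at general height, for these extraspecial groups (compare [SY]). The comparison in (b) was studied for classical and some finite groups in [Y1, D].

Among simply connected simple groups at odd primes, only $(E_8,3)$ now remains open. At the prime $2$, we do not settle $E_7$, $E_8$ or $\mathrm{Spin}_n$ with $n\ge15$.

Combining (a) with the known computation of $BP^*BF_4$, as stated in [Y2, §7], answers Yagita's question.

**Corollary B.** *At the prime $3$, the cycle map of $BF_4$ is injective and $x_8^2$ is algebraic. Additively,*
$$\mathrm{CH}^*(BF_4)_{(3)}\cong\mathbb Z_{(3)}[x_{36},x_{48}]\otimes\bigl(\mathbb Z_{(3)}\{1,3x_4\}\oplus E\oplus x_{26}\mathbb F_3[x_{26}]\bigr).$$

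The notation is that of [Y2]. Subscripts are topological degrees, and $E$ is spanned over $\mathbb Z_{(3)}[x_4,x_8]$ by the products $ab$ with $a,b\in\{x_4,x_8,x_{20}\}$.

### Method

Baek [B] constructs a missing characteristic class for $\mathrm{Spin}_{10}$ by proper equivariant push-forward from the cone over the closed orbit in $\mathbb P(V)$, where $V$ is a half-spin representation. We use push-forwards from the cones over all the orbits.

In Chow theory, such stratifications (the method of [Ve]) give generators but leave the relations uncontrolled. In cobordism the localization sequences become short exact. The push-forwards and the Euler class of $V$ then account for all of $MU^*BG$, and the comparison problem for $G$ reduces to the same problem for the stabilizers. No cohomology ring has to be computed.

Two further tools handle the stabilizers. One is a cobordism form of the Atiyah–Bott lemma [AB]; a related form is in [PT]. The other is a cobordism form of Totaro's algebraic Becker–Gottlieb transfer [T2].

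## 2. Pure and good stacks

Varieties are quasi-projective and equidimensional, and may be disconnected. Fix $\Lambda\subset\mathbb Q$. For a smooth variety $Y$ put
$$\mathsf A^{2i}(Y)=\Omega^i(Y)\otimes\Lambda,\qquad \mathsf A^{2i+1}(Y)=0,\qquad \mathsf M^i(Y)=MU^i(Y(\mathbb C))\otimes\Lambda,$$
where $\Omega^*$ is algebraic cobordism. We use the following facts from [LM].

- There is a natural ring map $\mathsf A\to\mathsf M$, compatible with projective push-forwards and Chern classes. It is an isomorphism for a point.
- $\Omega^*$ is invariant under affine bundles and satisfies the projective bundle formula.
- For $Z\subset Y$ smooth and closed of codimension $c$, the sequence $\Omega^{i-c}(Z)\to\Omega^i(Y)\to\Omega^i(Y\setminus Z)\to0$ is exact.
- $\Omega^*(Y)\otimes_{\mathbb L}\mathbb Z=\mathrm{CH}^*(Y)$, and $\Omega^i(Y)=0$ for $i>\dim Y$. In particular the kernel of $\Omega^0(Y)\to\mathrm{CH}^0(Y)$ is nilpotent.

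A *stack* will mean a quotient $\mathcal X=[X/G]$, where $X$ is smooth and has a $G$-linearized ample line bundle. An *approximation* of $\mathcal X$ is a sequence $X_1\to X_2\to\cdots$ of smooth varieties over $\mathcal X$ with two properties:

1. Every map from a smooth affine variety to $\mathcal X$ lifts to some $X_n$.
2. Any two lifts are joined in some $X_{n'}$ by a chain of $\mathbb A^1$-homotopies over $\mathcal X$.

The *standard* approximation is $X_n=(X\times U_n)/G$, where $U_n$ is the space of surjections from $\mathbb C^n$ onto a faithful representation. Here a lift is a system of $n$ generating sections of a vector bundle, so lifts exist. Two lifts $f,g$ are joined by the linear homotopies $(f,0)\sim(f,g)\sim(0,g)\sim(g,g)\sim(g,0)$.

A product of approximations is an approximation of the product. By Jouanolou's trick and homotopy invariance, the pro-abelian groups
$$\mathsf A^i(\mathcal X)=\{\mathsf A^i(X_n)\}_n,\qquad \mathsf M^i(\mathcal X)=\{\mathsf M^i(X_n)\}_n$$
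are independent of the approximation and are functorial in $\mathcal X$.

Pro-abelian groups form an abelian category, in which levelwise exact sequences are exact. A tower $\{P_n\}$ is zero there if and only if, for each $n$, some transition map $P_{n'}\to P_n$ vanishes. Write $\mathrm{Ker}^i(\mathcal X)$ and $\mathrm{Cok}^i(\mathcal X)$ for the kernel and cokernel of $\mathsf A^i(\mathcal X)\to\mathsf M^i(\mathcal X)$.

**Definition.** A stack $\mathcal X$ is *$\Lambda$-pure* if $\mathrm{Ker}^i(\mathcal X)=\mathrm{Cok}^i(\mathcal X)=0$ for all $i\in\mathbb Z$. It is *good away from $m$* if, for every $\Lambda$ containing $1/m$ and every $\Lambda$-pure stack $\mathcal Y$, the product $\mathcal X\times\mathcal Y$ is $\Lambda$-pure. *Good* means good away from $1$. We apply these terms to a group $G$ through $BG$.

A good stack is pure, and products of good stacks are good. We also have a patching rule:
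$$\text{good away from } m \text{ and away from } m'\ \Longrightarrow\ \text{good away from }\gcd(m,m'). \tag{2}$$
Indeed, suppose that $m$ and $m'$ generate the unit ideal of $\Lambda$. Then a map of $\Lambda$-modules is zero if it vanishes after inverting $m$ and after inverting $m'$.

**Proposition 2.1.** *If $BG$ is $\Lambda$-pure, then (a), (b) and (c) of Theorem A hold.*

*Proof.* Use the standard approximation. The spaces $X_n(\mathbb C)$ have finite homotopy type, and their maps to $BG$ have connectivity tending to infinity. So they can be used in place of the skeleta.

(b) The map $X_n\to X_{n+1}$ is the zero section of a vector bundle followed by an open immersion. Hence the towers $\mathsf A^i$ have surjective transition maps. By purity $\varprojlim^1\mathsf M^i=0$. The Milnor sequence now identifies the complex cobordism of $BG$ with $\varprojlim\mathsf A^*(X_n)$, which is its algebraic cobordism.

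(a) We have $\mathrm{CH}^i(X_n)=\mathrm{CH}^iBG$ for $n\gg0$. So it suffices to show that
$$\mathsf A^*(X_n)/\mathbb L^{<0}\mathsf A^*(X_n)\longrightarrow \mathsf M^*(X_n)/\mathbb L^{<0}\mathsf M^*(X_n) \tag{3}$$
is a pro-isomorphism in each degree. Its cokernel is a quotient of $\mathrm{Cok}$, hence zero.

For the kernel, fix $i$ and $n$. Choose $n'$ such that $\mathrm{Ker}^i_{n'}\to\mathrm{Ker}^i_n$ is zero. Then choose $n''$ such that $\mathrm{Cok}^j_{n''}\to\mathrm{Cok}^j_{n'}$ is zero for all $j>i$. This is possible because $\mathsf M^j(X_{n'})=0$ for large $j$.

Suppose that $\alpha\in\mathsf A^i(X_{n''})$ maps into $\mathbb L^{<0}\mathsf M^*$. On $X_{n'}$, it differs from an element of $\mathbb L^{<0}\mathsf A^*$ by an element of $\mathrm{Ker}^i_{n'}$. So on $X_n$ it lies in $\mathbb L^{<0}\mathsf A^*$, as required.

(c) By (3), each $\mathrm{CH}^iBG\otimes\Lambda$ embeds in a finitely generated $\Lambda$-module. For $G\subset GL_N$, the ring $\mathrm{CH}^*BG$ is generated as a $\mathbb Z[c_1,\dots,c_N]$-module in degrees at most $\dim GL_N/G$ [T1, §14]. ∎

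## 3. Gluing, removal and descent

In Lemmas 3.1–3.3, 4.1 and 4.2, "good" may be read throughout as "good away from $m$". The geometric hypotheses in this section are preserved under taking the product with a stack $\mathcal Y$. It therefore suffices to prove the corresponding statements about purity.

**Lemma 3.1.** *An affine bundle over $\mathcal X$ is good if and only if $\mathcal X$ is. A group is good if and only if a Levi factor is. If $\mathcal X$ is good, so is $\mathbb P(E)$ for every vector bundle $E$ on $\mathcal X$.*

*Proof.* Use homotopy invariance and the projective bundle formula. If $G=U\rtimes K$ with $U$ unipotent, the lower central series of $U$ factors $BK\to BG$ into affine bundles. ∎

For a vector bundle $E$, let $E^\times$ be the complement of the zero section.

**Lemma 3.2 (gluing and cones).**

(i) *Let $\mathcal Z\subset\mathcal X$ be a smooth closed substack with complement $\mathcal U$. If $\mathcal Z$ and $\mathcal U$ are good, so is $\mathcal X$.*

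(ii) *Let $E$ be a vector bundle of rank $r>0$ on $\mathcal X$. If $E^\times$ is good, so is $\mathcal X$.*

*Proof.* Let $\mathcal Z$ have codimension $c$, and assume only that $\mathcal U$ is pure. The map $\mathsf A^i(\mathcal X)\to\mathsf A^i(\mathcal U)\cong\mathsf M^i(\mathcal U)$ is an epimorphism for all $i$. So the topological Gysin sequence breaks into short exact sequences, and we obtain a diagram with exact rows:
$$\begin{array}{ccccccccc}
&&\mathsf A^{i-2c}(\mathcal Z)&\to&\mathsf A^i(\mathcal X)&\to&\mathsf A^i(\mathcal U)&\to&0\\
&&\downarrow&&\downarrow&&\downarrow{\scriptstyle\cong}\\
0&\to&\mathsf M^{i-2c}(\mathcal Z)&\to&\mathsf M^i(\mathcal X)&\to&\mathsf M^i(\mathcal U)&\to&0.
\end{array}$$
By the snake lemma, the push-forwards
$$\mathrm{Ker}^{i-2c}(\mathcal Z)\to\mathrm{Ker}^i(\mathcal X),\qquad \mathrm{Cok}^{i-2c}(\mathcal Z)\to\mathrm{Cok}^i(\mathcal X) \tag{4}$$
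are epimorphisms. This proves (i).

For (ii), apply (4) to the zero section of $E$. Let $e=c_r(E)$, and let $P$ be either $\mathrm{Ker}(\mathcal X)$ or $\mathrm{Cok}(\mathcal X)$. Then $e^k:P^{i-2rk}\to P^i$ is an epimorphism for all $i$ and $k$. Given $n$, choose $k$ with $rk>\dim X_n$. For some $n'$, the image of $P^i_{n'}\to P^i_n$ lies in $e^kP_n^{i-2rk}=0$. Hence $P^i=0$. ∎

**Lemma 3.3 (removal).** *Let $\mathcal Z=[Z/K]$ be a smooth closed substack of $\mathcal X$, with normal bundle $N$. Suppose that a central cocharacter of $K$ acts trivially on $Z$ and has no zero weight on $N$. If $\mathcal X$ and $\mathcal Z$ are good, so is $\mathcal X\setminus\mathcal Z$.*

*When $Z$ is a point, it suffices that the cocharacter be central in a Levi factor of $K$.*

*Proof.* We show that multiplication by the Euler class $e(N)$ is a monomorphism on $\mathsf M^*(\mathcal Z)$. By the self-intersection formula, the push-forward to $\mathcal X$ is then a monomorphism. So both $\mathsf A^*$ and $\mathsf M^*$ of the complement are cokernels of the push-forward, and purity follows. The assertion about $e(N)$ is unchanged on passing to a Levi factor, which gives the last sentence of the lemma.

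The multiplication $\mathbb G_m\times K\to K$ gives a map $a:B\mathbb G_m\times\mathcal Z\to\mathcal Z$ that has a section. So $a^*$ is a monomorphism, and it suffices to treat the Euler class of
$$a^*N=\bigoplus_{w\ne0}\mathcal O(w)\boxtimes N_w .$$
Use the approximation $\mathbb P^{n-1}\times Z_n$. We have $\mathsf M^*(\mathbb P^{k-1}\times Z_n)=\mathsf M^*(Z_n)[t]/t^k$, and the Euler class is the truncation of a power series $f(t)$. It is enough to find, for each $n$, an integer $d$ such that for all $k$ and all $\alpha\in\mathsf M^*(Z_n)[t]$,
$$f\alpha\equiv0 \pmod{t^{k+d}}\ \Longrightarrow\ \alpha\equiv0\pmod{t^k}. \tag{5}$$

We may assume that $Z_n$ is connected. The skeletal filtration of $MU^*(Z_n)$ is finite, and its quotients are $MU_*MU$-comodules that are finitely presented over $\mathbb L$. On these quotients $f$ acts as its restriction to a point, which is
$$f_0(t)=\prod_w[w](t)^{\operatorname{rk}N_w}.$$
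Here $[w](t)$ is the $w$-series of the universal formal group law.

By Landweber's filtration theorem [L], each such comodule has a finite filtration whose quotients are shifts of $\mathbb L$ or of $\mathbb L/(p,v_1,\dots,v_{h-1})$ with $h<\infty$. These rings are domains, over which the formal group law has characteristic zero or finite height. So $f_0$ is nonzero over each of them. Therefore (5) holds on each quotient, also after tensoring with $\Lambda$, with $d$ the order of vanishing of $f_0$. Property (5) passes to extensions of modules, with the integers $d$ adding. ∎

**Lemma 3.4 (descent).** *Let $X$ and $F$ be smooth $G$-varieties, let $d=\dim F$, and let $q$ be a nonzero integer. Assume one of the following.*

(i) *$F$ is projective, and $q$ is the degree on $F$ of an integral polynomial $\xi$ of codimension $d$ in Chern classes of equivariant vector bundles.*

(ii) *$q$ is the Euler characteristic $\chi(F)$.*

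*If $[(X\times F)/G]$ is good away from $m$, then $[X/G]$ is good away from $mq$.*

*In particular, if $H\subset G$, $\chi(G/H)\neq0$ and $[X/H]$ is good away from $m$, then $[X/G]$ is good away from $m\,\chi(G/H)$.*

*Proof.* In case (i) put $\bar F=F$. In case (ii), use equivariant resolution of singularities to choose a smooth projective equivariant compactification $\bar F$ with normal crossing boundary $D$. After blowing up the strata, we may assume that $D=\bigcup D_j$ with each $D_j$ smooth and $G$-stable. Let $E$ be the bundle of $1$-forms with logarithmic poles along $D$, and put $\xi=c_d(E)$. Its degree is $(-1)^d\chi(F)$.

Let $Y_n\subset\bar Y_n$ be the standard approximations of $[(X\times F)/G]\subset[(X\times\bar F)/G]$, and let $\pi:\bar Y_n\to X_n$ be the projection. We keep the names $D_j$, $E$ and $\xi$ on $\bar Y_n$, with Chern classes now taken in cobordism.

We claim that, in both theories, $\xi$ annihilates the kernel of restriction to $Y_n$. Only case (ii) needs proof.

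In $\mathsf A$, the kernel is spanned by push-forwards from the $D_j$. The residue map is a surjection $E|_{D_j}\to\mathcal O$, so $\xi|_{D_j}=0$. The projection formula gives the claim.

In $\mathsf M$, patch the local sections $\sum_j dz_j/z_j$ by a partition of unity. This gives a continuous section of $E$ with residue $1$ along every $D_j$. It is nowhere zero on a neighbourhood $O$ of $D$, so $\xi|_O=0$. Since $\bar Y_n=O\cup Y_n$, the product of $\xi$ with a class vanishing on $Y_n$ is zero.

The class $u=\pi_*\xi\in\mathsf A^0(X_n)$ is $\pm q$ plus a nilpotent element. It is therefore a unit when $1/q\in\Lambda$. Define
$$\tau(\alpha)=u^{-1}\pi_*(\xi\alpha).$$
This map satisfies $\tau\pi^*=\mathrm{id}$, and it commutes with the transition maps and with $\mathsf A\to\mathsf M$. By the claim, it factors through the images $I_{\mathsf A}$ and $I_{\mathsf M}$ of restriction to $Y_n$.

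Now $I_{\mathsf A}=\{\mathsf A(Y_n)\}$, and the composite $I_{\mathsf A}\to I_{\mathsf M}\subset\{\mathsf M(Y_n)\}$ is an isomorphism by hypothesis. Hence $I_{\mathsf A}\to I_{\mathsf M}$ is an isomorphism. The comparison map of $[X/G]$ is a retract of it. ∎

We will use repeatedly that $\chi(G/H)=|W_G|/|W_H|$ for connected reductive groups $H\subset G$ of equal rank.

## 4. First examples of good groups

**Lemma 4.1.** *If $G$ has finitely many orbits on a smooth variety $X$ and all stabilizers are good, then $[X/G]$ is good. If moreover $X$ is $V\setminus0$ or $\mathbb P(V)$ for a nonzero representation $V$, then $G$ is good.*

*Proof.* Remove closed orbits one at a time and use Lemma 3.2(i). Then apply Lemma 3.2(ii) to $V$, or Lemma 3.4(i) to the top power of $c_1(\mathcal O(1))$. ∎

**Lemma 4.2.** *Let $K\subset G$ be a closed subgroup.*

(i) *If $K$ is good and is the kernel of a surjection $G\to\mathbb G_m$, then $G$ is good.*

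(ii) *If $G=KZ$ with $Z$ central and diagonalizable, then $G$ is good if and only if $K$ is.*

*In particular, diagonalizable groups are good, and a connected reductive group is good if and only if its derived group is.*

*Proof.* (i) We have $BK=E^\times$ for a line bundle $E$ on $BG$. Apply Lemma 3.2(ii).

(ii) First let $Z$ be a torus. Then $G/K$ is a torus, so there is a chain $K=K_0\subset\dots\subset K_r=G$ with $K_j/K_{j-1}\cong\mathbb G_m$. The central subgroup $Z\cap K_j$ surjects onto this quotient. Goodness passes up the chain by (i). It passes down the chain by Lemma 3.3, applied to the zero section of the line bundle.

In general, embed $Z$ in a torus $S$. The group $(G\times S)/Z$ equals both $GS$ and $KS$, so the first case applies twice. ∎

Write $H\wr2$ for $(H\times H)\rtimes\mathbb Z/2$.

**Lemma 4.3.** *The groups $H$ and $H\wr2$ are good when $H$ is diagonalizable or is one of $SL_n$, $Sp_{2n}$, $SO_n$, $G_2$.*

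*Proof.* *Diagonalizable groups.* We induct on the number of direct factors $\mathbb G_m$ or $\mu_k$. Suppose that $D$ is diagonalizable and $D\wr2$ is good. Let $G=(D\times\mathbb G_m)\wr2$ act on $\mathbb A^2$ through $\mathrm{diag}(t_1^k,t_2^k)$ and the exchange of coordinates. There are three orbits, with stabilizers
$$G,\qquad D^2\times\mu_k\times\mathbb G_m,\qquad (D\times\mu_k)\wr2 .$$
Taking $k=1$, Lemma 4.1 shows that $G$ is good. For general $k$, remove the first two orbits by Lemma 3.3, using the diagonal $\mathbb G_m$ and the last factor $\mathbb G_m$ respectively. This shows that $(D\times\mu_k)\wr2$ is good.

*Classical groups.* Each of these groups $H$ has finitely many orbits on the variety $\mathrm{Fl}$ of complete flags in its standard representation. The stabilizers $H_x$ are triangular, so their Levi factors are diagonalizable. Some monomial $\prod c_1(L_i)^{a_i}$ in the tautological line bundles has degree $\pm1$. Hence $H$ is good by Lemmas 4.1 and 3.4(i).

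The group $H\wr2$ has finitely many orbits on $\mathrm{Fl}\times\mathrm{Fl}$, with stabilizers of the forms $H_x\times H_y$ and $H_x\wr2$. These are good. The class $\prod c_2(\mathrm{pr}_1^*L_i\oplus \mathrm{pr}_2^*L_i)^{a_i}$ has degree $1$, so $H\wr2$ is good.

*The group $G_2$.* We have $\chi(G_2/SL_3)=2$ and $\chi(G_2/SO_4)=3$. For the wreath products the corresponding numbers are $4$ and $9$. Apply Lemma 3.4 and (2). ∎

**Lemma 4.4.** *Let $K$ be a reductive group with a normal subgroup $S$ such that $[K:S\,Z(K)]\le2$. Then $K$ is good in each of the following cases.*

(i) *$S=SL_n$.*

(ii) *$S=H\times H$ with $H=SL_3$ or $G_2$, and each element of $K$ either acts on $S$ by an inner automorphism or exchanges the two factors.*

*Proof.* By Lemma 4.2 we may assume that the index is $2$. Choose $\sigma\notin S\,Z(K)$. It acts on $S$ by an outer automorphism, since otherwise some element of $S\sigma$ would be central.

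Multiply $\sigma$ by an element of $S$ so that it acts as an involution $\theta$ of the following form. In case (i), $\theta(g)={}^tg^{-1}$ and $n\ge3$. In case (ii), $\theta$ is the swap for a suitable identification of the two factors. Then $\sigma^2\in Z(K)$.

By Lemma 4.2(ii) we may enlarge $Z(K)$ to a central torus, and then rescale $\sigma$ so that $\sigma^2=1$. By the same lemma it suffices to treat $S\rtimes\langle\theta\rangle$. Case (ii) now follows from Lemma 4.3.

For (i), put $A_n=GL_n\rtimes\langle\theta\rangle$ and $B_n=SL_n\rtimes\langle\theta\rangle$. They act on $\mathbb C^n\oplus\mathbb C^n$ by
$$g(v,w)=(gv,{}^tg^{-1}w),\qquad \theta(v,w)=(w,v).$$
The $A_n$-orbits on $\mathbb P^{2n-1}$ are represented by $[e_1,e_1]$, by $[e_1,e_2]$ if $n\ge2$, and by $[e_1,0]$. Levi factors of their stabilizers are
$$\mu_2\times A_{n-1},\qquad \mathbb G_m\times A_{n-2},\qquad \mathbb G_m\times GL_{n-1}.$$
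In the middle case, $\mathbb G_m$ consists of the matrices $\mathrm{diag}(t,t^{-1},1,\dots,1)$. Since $A_0=\mathbb Z/2$, induction shows that every $A_n$ is good.

We now prove (i) by induction on $n$. If $n$ is odd, $B_n$ contains the good subgroups $SL_n$ and $A_{n-1}$, with quotients of Euler characteristic $2$ and $n$. So $B_n$ is good by Lemma 3.4 and (2).

If $n\ge4$ is even, $B_n$ has the same three orbits as $A_n$. The first stabilizer is $\{\pm I\}\times B_{n-1}$. A Levi factor of the second contains $\mathbb G_m\times SL_{n-2}$ with index $2$, and this $\mathbb G_m$ is central, so it is good by induction. A Levi factor of the third is $GL_{n-1}$. Lemma 4.1 completes the proof. ∎

## 5. Groups of type A

Let $p$ be a prime. Let $\bar N=\bar T\rtimes C_p\subset PGL_p$, where $\bar T$ is the diagonal torus and $C_p$ permutes the coordinates cyclically.

**Proposition 5.1.** *The group $\bar N$ is good. The group $PGL_n$ is good away from the product of the primes whose squares divide $n$.*

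*Proof.* Adapting an idea of [Vi], let $\bar N$ act by conjugation on the projectivized span of the matrix units $E_{i,i+1}$, $i\in\mathbb Z/p$. The map $\bar T\to\mathbb G_m^p/\mathbb G_m$ given by $t\mapsto(t_i/t_{i+1})$ is an isogeny of degree $p$. So $\bar T$ is transitive on the points with a given support.

A point with proper support has its stabilizer inside $\bar T$. A point with full support has a stabilizer of order $p^2$, which is abelian. Thus $\bar N$ is good by Lemma 4.1.

We have $\chi(PGL_p/\bar N)=(p-1)!$. The group $PGL_p$ also contains the Levi subgroup $GL_{p-1}$, with quotient of Euler characteristic $p$. Hence $PGL_p$ is good by Lemma 3.4 and (2).

For $k$ a multiple of $p$, put $H_k=(GL_p\times GL_k)/\mathbb G_m$, so that $H_0=PGL_p$. For $k>0$, the nonzero orbits of $H_k$ on $\mathrm{Hom}(\mathbb C^p,\mathbb C^k)$ are indexed by the rank $r$. A Levi factor of the stabilizer is
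$$(GL_r\times GL_{p-r}\times GL_{k-r})/\mathbb G_m .$$
For $r=p$ this is $H_{k-p}$. For $0<r<p$ its derived group is $SL_r\times SL_{p-r}\times SL_{k-r}$, because $\gcd(r,p-r)=1$. By induction, every $H_k$ is good.

Using the Levi subgroups $GL_{n-1}$ and $H_{n-p}$, we see that $PGL_n$ is good away from $n$, and away from $\binom np$ for each prime $p\mid n$. Since $\binom np\equiv n/p\pmod p$, the result follows from (2). ∎

**Proposition 5.2.** *Let $p$ be odd, let $a$ be prime to $p$, and put $C=\{(\zeta,\zeta^a):\zeta\in\mu_p\}$. Then $(SL_p\times SL_p)/C$ is good away from $(p-1)!$.*

*Proof.* Let $N=T\rtimes C_p\subset SL_p$ be the preimage of $\bar N$. The group $N\cdot\mathbb G_m=\mathbb G_m^p\rtimes C_p$ has finitely many orbits on $\mathbb C^p\setminus0$, and each stabilizer is a torus or is cyclic of order $p$. So $N$ is good by Lemmas 4.1 and 4.2.

By Lemmas 3.4 and 4.2, it suffices to show that $G=(N\times GL_p)/C$ is good away from $(p-1)!$. Let $W=\mathbb C^p$, with $t\in T$ acting as $t^a$ and $C_p$ permuting the coordinates. Then $G$ acts on $\mathrm{Hom}(W,\mathbb C^p)$. Let $Y_r$ be the locus of maps of rank $r$. By Lemma 3.2 it suffices to treat $[Y_r/G]$ for $1\le r\le p$.

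We have $[Y_p/G]=B\bar N$, which is good. Now let $r<p$. Let $S_r$ be the space of surjections $W\to\mathbb C^r$, and let $P\subset GL_p$ be the stabilizer of $\mathbb C^r$. Then
$$[Y_r/G]=[S_r/((N\times P)/C)].$$
For the diagonal torus $D\subset P$ we have $\chi(P/D)=r!\,(p-r)!$. By Lemma 3.4, it suffices to show that $[S_r/K]$ is good, where $K=(N\times D)/C$.

We prove by induction on $j\le r$ that $[S_j/K]$ is good. For $j=0$ this holds because $K=ND$ with $D$ central. A point of $S_j$ is a $j$-tuple of independent linear forms on $W$. Let $Q$ be the bundle on $S_{j-1}$ whose fibre is $W^\vee$ modulo the span of the first $j-1$ forms. Then $S_j$ is an affine bundle over $Q^\times$. The $j$-th factor of $D$ acts trivially on $S_{j-1}$ and with weight $1$ on $Q$. Lemmas 3.3 and 3.1 complete the induction. ∎

## 6. Spin groups and exceptional groups

### 6.1. Passing between spin groups

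For $a_1+\dots+a_k=n\ge1$, let $\Gamma(a_1,\dots,a_k)$ be the preimage in $\mathrm{Spin}_n$ of $S(O_{a_1}\times\dots\times O_{a_k})$. Let $\mathcal P(n)$ be the statement that all these groups with sum $n$ are good. The statements $\mathcal P(1)$ and $\mathcal P(2)$ hold, since the groups involved are diagonalizable.

**Lemma 6.1.** *Let $k\ge1$, and assume $\mathcal P(n)$ for $n\le2k$. If one of $\mathrm{Spin}_{2k+1}$ and $\mathrm{Spin}_{2k+2}$ is good, then $\mathcal P(2k+1)$ and $\mathcal P(2k+2)$ both hold.*

*Proof.* Let $n$ be $2k+1$ or $2k+2$. Let $\Gamma=\Gamma(a_1,a_2,\dots)$ have sum $n$, with $a_1\ge2$. It has two orbits on $\mathbb P^{a_1-1}$: the quadric and its complement. This also holds for $a_1=2$, because $n\ge3$ implies that $\Gamma$ surjects onto $O_2$.

The open orbit has stabilizer $\Gamma'=\Gamma(1,a_1-1,a_2,\dots)$. The stabilizer of a point of the quadric has Levi factor $\mathrm{Spin}_2\cdot\Gamma(a_1-2,a_2,\dots)$. The torus $\mathrm{Spin}_2$ is central in this group, so the group is good by $\mathcal P(n-2)$. This torus acts nontrivially on the normal line, which is a fibre of $\mathcal O(2)$.

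If $\Gamma'$ is good, then $\Gamma$ is good by Lemma 4.1. If $\Gamma$ is good, then $\Gamma'$ is good by Lemmas 3.1 and 3.3. Repeating this step shows that each group with sum $n$ is good if and only if the finite group $\Delta_n=\Gamma(1,\dots,1)$ is good.

In the Clifford algebra, $\Delta_n=\{\pm e_I:|I|\text{ even}\}$. So $\Delta_{2k+2}$ is generated by $\Delta_{2k+1}$ and the central element $e_1\cdots e_{2k+2}$. By Lemma 4.2(ii), one of these two groups is good if and only if the other is. ∎

### 6.2. Five representations

We use the classical orbit decompositions below; see [I] for the spin groups, [As] for $E_6$ and [H] for $E_7$. In each row except the second, $V$ has an invariant form $f$ of the stated degree, each nonzero level set of $f$ is one orbit, and $\{f=0\}$ has finitely many orbits. In the second row we put $f=0$, and $V$ has two nonzero orbits.

| $G$ | $\dim V$ | $\deg f$ | $G_v$ for $f(v)\ne0$ | Levi factors of $G_v$ for $f(v)=0$, $v\ne0$ |
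|---|---|---|---|---|
| $\mathrm{Spin}_7$ | 8 | 2 | $G_2$ | $SL_3$ |
| $\mathrm{Spin}_{10}$ | 16 | – | – | $\mathrm{Spin}_7$, $SL_5$ |
| $\mathrm{Spin}_{12}$ | 32 | 4 | $SL_6$ | $Sp_6$, $\mathrm{Spin}_7\times SL_2$, $SL_6$ |
| $E_6$ | 27 | 3 | $F_4$ | $\mathrm{Spin}_9$, $\mathrm{Spin}_{10}$ |
| $E_7$ | 56 | 4 | $E_6$ | $F_4$, $\mathrm{Spin}_{11}$, $E_6$ |

In every row $G$ has finitely many orbits on $\mathbb P(V)$, and we will apply Lemma 4.1 to this action. The stabilizer $G_{[v]}$ of a line is related to $G_v$ as follows.

- If $f(v)=0$, the orbit of $v$ is a cone, because there are only finitely many such orbits. So $G_{[v]}/G_v=\mathbb G_m$. By Lemma 4.2(i), $G_{[v]}$ is good whenever $G_v$ is.
- If $f(v)\ne0$, then $G_{[v]}/G_v=\mu_{\deg f}$.

**Proposition 6.2.** *The statement $\mathcal P(n)$ holds for $n\le12$.*

*Proof.* We apply Lemma 6.1 repeatedly. The groups $\mathrm{Spin}_3=SL_2$ and $\mathrm{Spin}_5=Sp_4$ are good.

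For $\mathrm{Spin}_7$, the open orbit in $\mathbb P(V)$ has stabilizer $G_2\times\mu_2$. So $\mathrm{Spin}_7$ is good by the first row. The second row then shows that $\mathrm{Spin}_{10}$ is good.

The centre of $\mathrm{Spin}_{12}$ acts on $V$ through $\{\pm1\}$. So the stabilizer of a point of the open orbit contains $SL_6\cdot Z(\mathrm{Spin}_{12})$ with index $2$, and it is good by Lemma 4.4(i). The third row shows that $\mathrm{Spin}_{12}$ is good. ∎

**Proposition 6.3.** *The groups $F_4$ and $E_6$ are good. The group $E_7$ is good away from $2$, and $E_8$ is good away from $6$.*

*Proof.* Since $\chi(F_4/\mathrm{Spin}_9)=3$, the group $F_4$ is good away from $3$. It also contains a subgroup $(SL_3\times SL_3)/C$ of the form in Proposition 5.2, with quotient of Euler characteristic $1152/36=32$. So $F_4$ is good away from $2$. By (2), it is good.

For $E_6$, the open orbit in $\mathbb P(V)$ has stabilizer $F_4\times\mu_3$. So $E_6$ is good by the fourth row.

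For $E_7$, the stabilizer of a point of the open orbit contains $E_6$ with index $4$. It is good away from $2$ by Lemma 3.4. By the fifth row, so is $E_7$.

The group $E_8$ contains a subgroup $(SL_5\times SL_5)/C$ of the form in Proposition 5.2. The quotient has Euler characteristic
$$696729600/14400=2^8\cdot3^3\cdot7 .$$
So $E_8$ is good away from $42$.

The torsion index of $E_8$ has prime factors $2$, $3$ and $5$ [De]. By definition, it is the degree of a polynomial in first Chern classes of equivariant line bundles on $E_8/B$. The Borel subgroup $B$ is good, so $E_8$ is good away from $30$ by Lemma 3.4(i). Now apply (2). ∎

## 7. The groups $\mathrm{Spin}_{13}$ and $\mathrm{Spin}_{14}$

The half-spinors in dimension $14$ were classified by Popov [P]. We need to control the component groups of their stabilizers, and we obtain this information from the nilpotent classes of $E_8$.

Normalize the invariant form on $\mathfrak e_8$ so that coroots have square length $2$. For an $\mathfrak{sl}_2$-triple $(e,h,f)$, let $R$ be its centralizer in $E_8$. The centralizer of $e$ is $U\rtimes R$ with $U$ unipotent. The following table lists all nonzero classes with $(\operatorname{ad}e)^5=0$. See [C, §13.1] for the weighted diagrams, Lie types and component groups, and [Al, LS] for the precise groups.

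| class | $(h,h)$ | $R$ |
|---|---|---|
| $A_1$ | 2 | $E_7$ |
| $2A_1$ | 4 | $\mathrm{Spin}_{13}$ |
| $3A_1$ | 6 | $F_4\times SL_2$ |
| $4A_1$ | 8 | $Sp_8$ |
| $A_2$ | 8 | $E_6.2$ |
| $A_2+A_1$ | 10 | $SL_6.2$ |
| $A_2+2A_1$ | 12 | $(\mathrm{Spin}_7\times\mathrm{Spin}_3)/\mu_2$ |
| $A_2+3A_1$ | 14 | $G_2\times SL_2$ |
| $2A_2$ | 16 | $(G_2\times G_2).2$ |

In the rows $A_2$ and $A_2+A_1$, the identity component $R^\circ$ is a subsystem subgroup, and the other component acts on it by outer automorphisms.

**Proposition 7.1.** *The statements $\mathcal P(13)$ and $\mathcal P(14)$ hold.*

*Proof.* By Lemma 6.1 it suffices to show that $\mathrm{Spin}_{14}$ is good.

Let $\lambda$ be the fundamental coweight of $E_8$ whose centralizer $L$ has derived group $\mathrm{Spin}_{14}$. Then $(\lambda,\lambda)=4$, and $\lambda$ defines a grading $\mathfrak e_8=\mathfrak g_{-2}\oplus\dots\oplus\mathfrak g_2$ in which $\mathfrak g_1$ is a half-spin representation. The group $L$ has finitely many orbits on $\mathfrak g_1$ [Vn]. By Lemmas 4.1 and 4.2, it suffices to show that $L_e$ is good for each nonzero $e\in\mathfrak g_1$.

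The grading forces $(\operatorname{ad}e)^5=0$, so $e$ occurs in the table. Choose the triple with $h\in\mathfrak g_0$ and $f\in\mathfrak g_{-1}$, and put $\nu=2\lambda-h$. This cocharacter centralizes $e$ and $f$, so it is a cocharacter of $R$. It is orthogonal to $h=[e,f]$. Hence
$$(\nu,\nu)=16-(h,h).$$
The torus $\lambda(\mathbb G_m)$ normalizes both $U$ and $R$, so $L_e=U^\lambda\rtimes R^\lambda$. Since $h$ centralizes $R$, a Levi factor of $L_e$ is
$$K=R^\lambda=C_R(\nu).$$
We show that $K$ is good in each case.

*Connected $R$.* Here $\nu\ne0$, so $K$ is a proper Levi subgroup of $R$. Outside the row $A_2+2A_1$, its derived group is a product of groups among $SL_n$, $Sp_{2n}$, $F_4$, $E_6$ and $\mathrm{Spin}_n$ with $n\le12$. All of these are good.

In the row $A_2+2A_1$, we have $R=\Gamma(7,3)^\circ$. The derived group of $K$ is a product of special linear groups and a group $\Gamma(a,b)^\circ$, with $a\le7$ and $b\le3$ both odd. Since $S(O_a\times O_b)=(SO_a\times SO_b)\cdot\{\pm1\}$, the group $\Gamma(a,b)$ is generated by $\Gamma(a,b)^\circ$ and a finite central subgroup. So $K$ is good by Proposition 6.2 and Lemma 4.2.

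*The class $A_2$.* Here $h$ is twice a coroot. So $\nu/2=\lambda-h/2$ is a cocharacter of $E_6$ of square length $2$, that is, a coroot. Its centralizer in $E_6$ is $SL_6\cdot\nu(\mathbb G_m)$. This subgroup has index at most $2$ in $K$, and $\nu(\mathbb G_m)$ is central in $K$. Lemma 4.4(i) applies.

*The class $A_2+A_1$.* Here $\nu$ is a cocharacter of $SL_6$ of square length $6$. Up to permutation, it is $\pm(2,-1,-1,0,0,0)$ or $(1,1,1,-1,-1,-1)$. An outer automorphism of $SL_6$ sends $\nu$ to a conjugate of $-\nu$.

In the first case $\nu$ is not conjugate to $-\nu$. So $K$ is a Levi subgroup of $SL_6$, and it is good. In the second case $K^\circ=(SL_3\times SL_3)\cdot\nu(\mathbb G_m)$, and an outer automorphism fixing $\nu$ exchanges the two blocks. Lemma 4.4(ii) applies.

*The class $2A_2$.* Here $\nu=0$ and $K=(G_2\times G_2).2$. Every automorphism of $G_2$ is inner, so Lemma 4.4(ii) applies. ∎

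## 8. Proof of Theorem A

The group $\Delta_{2k+1}$ is extraspecial of order $2^{2k+1}$. It is good for $k\le6$ by Propositions 6.2 and 7.1. The two extraspecial groups of this order have isomorphic central products with $\mu_4$. So both are good by Lemma 4.2(ii).

Together with Propositions 5.1, 6.2, 6.3 and 7.1, this shows that each group in Theorem A is good away from the stated $m$. Proposition 2.1 gives (a), (b) and (c).

For (d), fix $p$ and $h$, and change the definitions as follows. Call $\mathcal X$ pure if the towers $\{K(h)^i(X_n)\}$ are zero for all odd $i$. Call it good away from $m$ if $p\mid m$, or if its product with every pure stack is pure. Rule (2) is then immediate.

Since $K(h)$ is an $MU$-module spectrum, it has Gysin sequences, a projective bundle formula and a projection formula. The lemmas of Section 3 remain valid, for the following reasons.

- Lemmas 3.1 and 3.2(i) follow directly from these properties.
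- In Lemma 3.2(ii), the Euler class acts epimorphically on the odd towers and is nilpotent at each level.
- In Lemma 3.3, the skeletal quotients are free over the graded field $K(h)^*$, over which $f_0\ne0$. So (5) holds, and restriction to the complement is an epimorphism.
- In Lemma 3.4, the map $\tau$ shows that $K(h)^*(X_n)\to K(h)^*(Y_n)$ is injective when $p\nmid q$.

Sections 4–7 use goodness only through these lemmas, products and (2), so their conclusions hold with the new definitions. Finally, the groups $K(h)^i(X_n)$ are finite, so there is no $\varprojlim^1$ term. Hence $K(h)^{\mathrm{odd}}BG=0$ for $p\nmid m$. ∎
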